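\documentclass[12pt,a4paper]{amsproc}
\usepackage{amssymb}

\newcommand{\V}{{\mathfrak V}}
\newcommand{\B}{{\mathfrak B}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Local Finiteness of Varieties]{Undecidability of Local Finiteness \\ for Finitely Based Varieties of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a finite set of group laws defines a locally finite variety. This remains true inside the Burnside variety of exponent $pq$, for any two fixed, distinct and sufficiently large primes $p$ and $q$. Each variety in our construction either is locally finite or contains an infinite group with Kazhdan's property (T). As applications, it is undecidable whether a group law implies amenability, and whether a finitely based variety of semigroups is locally finite.
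\end{abstract}

\maketitle

\section{Introduction}

\noindent
The purpose of this paper is to settle the algorithmic form of the Burnside problem for varieties: \emph{can one decide, given finitely many group laws, whether all finitely generated groups satisfying them are finite?} The answer is negative, even when the exponent is fixed in advance.

Denote by $\B_n$ the variety of all groups of exponent dividing $n$. By a \emph{domino problem} we mean a set $\cP$ of $m\times m$ arrays of zeros and ones, for some $m\ge 1$. A \emph{solution} of $\cP$ is a function $\xi\colon\N^2\to\{0,1\}$ all of whose $m\times m$ blocks belong to $\cP$. Our main result is:

\begin{thm}\label{main}
There is a number $n_0$ such that, for any distinct primes $p,q\ge n_0$, no algorithm decides whether the subvariety of $\B_{pq}$ given by a finite set of laws is locally finite. More precisely, from a domino problem $\cP$ one can compute a finite set of laws defining a variety $\V_\cP\subseteq\B_{pq}$ such that:
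\begin{enumerate}
\item[a)] if $\cP$ has no solution, then $\V_\cP$ is locally finite;
\item[b)] if $\cP$ has a solution, then $\V_\cP$ contains an infinite finitely generated group with property {\rm (T)}.
\end{enumerate}
\end{thm}

The first assertion follows from (a) and (b), because the existence of a solution is undecidable by R.~Berger's theorem \cite{Berger}. That theorem is stated for Wang tilings of the plane. The passage to our form is standard: a tile is coded by a binary square with a corner marker, and by compactness the quadrant can be tiled exactly when the plane can.

\vskip2mm
The question has been non-trivial since P.S.~Novikov and S.I.~Adian showed that a variety of finite exponent need not be locally finite \cite{NA}. For semigroups it was studied by M.V.~Sapir. He found algorithms which decide whether the nil-semigroups of a finitely based variety are locally finite \cite{Sapir87}, and whether the restricted Burnside problem has a positive answer in it \cite{Sapir91}. These results leave open the local finiteness of the variety itself, the obstacle being the groups it contains. For groups, Yu.G.~Kleiman constructed a finitely based soluble variety with an undecidable set of laws \cite{Kleiman}. However, a soluble variety is locally finite exactly when it has finite exponent, and this is decidable. We refer to \cite{KS} for a survey, and to Section~\ref{comparison} for a closer comparison.

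\vskip2mm
The idea of the proof is to store information in the orders of elements. We build a group in which each non-trivial element has order $p$ or $q$, and in which the orders of the values of five words are prescribed. Each non-commuting pair of its elements has an integer \emph{rank}, and a fixed substitution makes the rank grow slowly. Two such ranks serve as coordinates in $\N^2$. The laws say that the orders of the word values describe a solution of $\cP$.

Several ingredients are borrowed. Our words are modelled on those of A.Yu.~Ol'shanskii \cite{Olsh85}, and groups with elements of various prescribed orders go back to his work \cite{OlshBook}. The iteration in Section~\ref{tower} follows T.~Delzant and M.~Gromov \cite{DG} and R.~Coulon \cite{Coulon}. Lifting a finite set to the last stage at which its energy is large, which underlies our ranks, is a device of R.~Coulon and M.~Steenbock \cite{CSt}. Uniform estimates are obtained by the limiting argument of M.~Bestvina and F.~Paulin \cite{Bestvina,Paulin}, which was applied to Burnside groups in \cite{CSe}.

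For varieties we refer to \cite{HN}, for hyperbolic groups to \cite{CDP,GH}, and for real trees to \cite{CM}. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. All actions are isometric left actions, and $\|g\|=\lim d(o,g^no)/n$ is the stable translation length. A tuple \emph{moves} a point by at most $t$ if each of its entries does. The \emph{energy} of a finite tuple $S$ is
$$E(S)=\inf_o\max_{g\in S}d(o,go).$$

\section{Some words acting on trees and on hyperbolic spaces}\label{words}

This section introduces the words used in the laws, and shows that their values determine their arguments. Recall that a group is a \emph{CSA group} if:
\begin{enumerate}
\item[(C1)] commutation is transitive on its non-trivial elements;
\item[(C2)] whenever $g$ commutes with $g^h$, it commutes with $h$.
\end{enumerate}
These are universal conditions, so they pass to subgroups, ultraproducts and direct limits. Applying (C2) twice we get:
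\begin{enumerate}
\item[(C3)] if $[g,h]\ne1$, then $[g,h]$ commutes with none of $g$, $h$, $[g,h]^g$.
\end{enumerate}

Put $N=200$ and
$$u_0(x,y)=[x^N,y^N],\qquad u(x,y)=[u_0(x,y)^N,(xy)^N].$$
A \emph{frame} in a group is a pair $\theta=(\tau,\kappa)$, where $\tau=(x,y,z)$ is a triple of elements and $\kappa\in\{0,1\}$. With it we associate the elements
$$a=u(x,u(x,y)),\quad b=u(x,u(x,z))^{x^\kappa},\quad v=u(a,b),\quad \gamma=[x,y].$$
The frame is \emph{good} if no two of $x,a,b$ commute. In this case $x$ commutes with neither $y$ nor $z$. For a large absolute constant $M$, chosen in Lemma~\ref{treerigid}, define
\begin{equation}\label{W}
W_s(\theta)=v^{M}T_1\,v^{2M}T_2\cdots v^{11M}T_{11},
\end{equation}
where
$$(T_1,\dots,T_{11})=(x,\,x,\,x,\,y,\,y,\,z,\,z,\,z^{-2},\,y^{-2},\,x^{-3},\,\gamma^s).$$
Unless stated otherwise, $s\in\{1,\dots,5\}$. Notice that $W_s=W_0\gamma^s$, and that $W_0=1$ whenever $[a,b]=1$.

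\vskip2mm
In Lemmas \ref{chain}--\ref{treerigid}, $\Gamma$ is a torsion-free CSA group acting on a real tree, and we assume:
\begin{equation}\label{tight}
\text{if $[g,h]\neq1$ and $(g,h)$ moves both $o$ and $o'$ by at most $t$, then $d(o,o')\le20t$.}
\end{equation}
Denote by $A_g$ the axis of $g$ if $g$ is hyperbolic, and its fixed subtree otherwise. We have $d(o,go)=\|g\|+2d(o,A_g)$. So displacement is a convex function, and the energy of a pair is attained. By \eqref{tight},
\begin{equation}\label{overlap}
\operatorname{diam}(A_g\cap A_h)\le20\max(\|g\|,\|h\|)\quad\text{if }[g,h]\ne1.
\end{equation}
In particular, elements fixing a common non-degenerate arc commute, and two hyperbolic elements commute exactly when their axes coincide. By (C2), the stabilizer of the axis of a hyperbolic element is its centralizer, which is abelian by (C1).

\begin{lem}\label{chain}
Let $\Lambda_j$, $j\in\Z$, be lines such that $w\Lambda_j=\Lambda_{j+k}$ for some $w\in\Gamma$, some $k\ge1$ and all $j$. Assume that the projections of $\Lambda_{j-1}$ and $\Lambda_{j+1}$ to $\Lambda_j$ are bounded and disjoint. Let $S_j$ be the shortest segment from the first projection to the second, and let $C_j$ join the end of $S_j$ to the beginning of $S_{j+1}$. Then $w$ is hyperbolic, its axis is $\Lambda=\cdots S_jC_jS_{j+1}C_{j+1}\cdots$, and
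$$S_j\subseteq\Lambda\cap\Lambda_j\subseteq C_{j-1}\cup S_j\cup C_j.$$
\end{lem}

\begin{proof}
The segment $C_j$ either lies in $\Lambda_j\cap\Lambda_{j+1}$ or is the bridge between these lines. The interior of $S_j$ misses $\Lambda_{j-1}$ and $\Lambda_{j+1}$. So the concatenation has no backtracking. It is a line along which $w$ translates. The connected set $\Lambda\cap\Lambda_j$ misses the interiors of $S_{j\pm1}$, which gives the inclusion.
\end{proof}

\begin{lem}\label{comm}
Let $[g,h]\ne1$ and $\mu=\max(\|g\|,\|h\|)>0$, and put $w=[g^N,h^N]$. Then $\|w\|\ge360\mu$, and $A_w$ shares a segment of length $180\mu$ with $A_g$ or $A_h$. Every non-trivial element commuting with $w$ has translation length at least $9\mu$.
\end{lem}

\begin{proof}
Interchanging $g$ and $h$ inverts $w$, so assume $\mu=\|g\|$. The element $g'=g^{h^N}$ does not commute with $g$, and $w=g^{-N}g'^N$. Put $\Lambda_{2j}=w^jA_g$ and $\Lambda_{2j-1}=w^jA_{g'}$. The neighbours of $A_g$ in this sequence are $A_{g'}$ and $g^{-N}A_{g'}$. Those of $A_{g'}$ are $g'^{-N}A_g$ and $A_g$. By \eqref{overlap} the projections have length at most $20\mu$. So Lemma~\ref{chain} applies with $|S_j|\ge180\mu$.

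If $e\ne1$ commutes with $w$, then $A_e\supseteq A_w$. If $\|e\|<9\mu$, then by \eqref{overlap} $e$ commutes with both $g$ and $g'$, contrary to (C1).
\end{proof}

\begin{lem}\label{univ}
Let $[x,y]\ne1$ and $E=E(x,y)>0$. Then $\|u(x,y)\|\ge360E$, and every non-trivial element commuting with $u(x,y)$ has translation length at least $9E$.
\end{lem}

\begin{proof}
By Lemma~\ref{comm} it suffices to show that $u_0=u_0(x,y)$ does not commute with $xy$, and that $\max(\|u_0\|,\|xy\|)\ge E$. Put $\mu=\max(\|x\|,\|y\|)$.

If $A_x$ meets $A_y$, then $E=\mu$ and $\|xy\|\le2\mu$. Both claims follow from Lemma~\ref{comm}.

Otherwise let $J=[o_1,o_2]$ be the bridge from $A_x$ to $A_y$. Then $\|xy\|=\|x\|+\|y\|+2|J|\ge E$, and $A_{xy}$ passes successively through
$$y^{-1}J,\quad[y^{-1}o_2,o_2],\quad J,\quad[o_1,xo_1],\quad xJ.$$
So it meets $A_x$ and $A_y$ in segments of length at most $\mu$. If $\mu>0$, then $u_0$ is hyperbolic with a different axis, by Lemma~\ref{comm}, and we are done.

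Let $\mu=0$, and suppose that $u_0$ commutes with $xy$. Then $A_{xy}\subseteq A_{u_0}$. If the fixed subtrees of $x^N$ and $y^N$ meet, then they cover $J$, and $u_0$ is elliptic and fixes $J$. So $u_0$ commutes with $x^N$ or $y^N$, contrary to (C3). Hence these subtrees are joined by a bridge $J'=[o_1',o_2']\subseteq J$. The $\langle u_0\rangle$-translates of the path
$$J',\quad x^{-N}J',\quad x^{-N}y^{-N}J',\quad x^{-N}y^{-N}x^NJ'$$
form a line. This line is $A_{u_0}=A_{xy}$, and the neighbours of $J'$ on it are $x^{-N}J'$ and $y^{-N}J'$. The segment $x^{-N}J'$ meets the fixed subtree of $x^N$ only in $o_1'$, while $x^N$ fixes $[o_1,o_1']$. Thus $o_1'=o_1$, and similarly $o_2'=o_2$. It follows that $x^{-N}J=xJ$ and $y^{-N}J=y^{-1}J$. Then $x^{N+1}$ and $y^{N-1}$ both fix $J$, so they commute. By (C1) so do $x$ and $y$, a contradiction.
\end{proof}

In the next two lemmas the constants implied by $O(\cdot)$ are absolute and do not depend on $M$.

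\begin{lem}\label{base}
Let $\theta$ be a good frame with $E(\tau)>0$. Then $\ell=\|v\|>0$, none of $x,y,z,\gamma$ commutes with $v$, and $\tau$ moves some point of $A_v$ by $O(\ell)$.
\end{lem}

\begin{proof}
Put $\mu=E(a,b)$. If $E(x,y)>0$, two applications of Lemma~\ref{univ} give $\|a\|\ge E(x,y)$. The same argument applies to $b$. So $E(x,y)\le\mu$ and $E(x,z)\le\mu$.

Choose points $o_1,o_2,o_3$ moved by at most $\mu$ by the pairs $(x,y)$, $(x,z)$, $(a,b)$ respectively, and let $o$ be their median. By convexity, $x$ moves $o$ by at most $\mu$, and $a$ and $b$ move it by $O(\mu)$. Apply \eqref{tight} to $(x,a)$ and the points $o,o_1$, and to $(x,b)$ and the points $o,o_2$. We find that $d(o,o_1)$ and $d(o,o_2)$ are $O(\mu)$. Thus $\tau$ moves $o$ by $O(\mu)$, and in particular $\mu>0$.

By Lemma~\ref{univ}, $\ell\ge360\mu$. The non-trivial elements $x,y,z,\gamma$ have translation lengths at most $4\mu$, so they do not commute with $v$. Finally, $v$ moves $o$ by $O(\mu)$, so $o$ is within $O(\mu)$ of $A_v$.
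\end{proof}

\begin{lem}\label{treerigid}
For sufficiently large $M$ the following holds. Let $\theta$ and $\theta'$ be good frames whose triples $\tau,\tau'$ have positive energy. Then $W=W_s(\theta)$ and $W'=W_{s'}(\theta')$ are hyperbolic. If their axes coincide, then $s=s'$, and $\tau'$ is conjugate to $\tau$ by a power of $W$.
\end{lem}

\begin{proof}
Put $n_j=jM$ for $1\le j\le11$, and extend $n_j$ and $T_j$ to all $j\in\Z$ with period $11$. Define $w_0=1$, $w_j=w_{j-1}v^{n_j}T_j$ and $\Lambda_j=w_{j-1}A_v$. Then $W\Lambda_j=\Lambda_{j+11}$. The element $w_{j-1}^{-1}$ takes $\Lambda_{j-1},\Lambda_j,\Lambda_{j+1}$ to
$$T_{j-1}^{-1}A_v,\qquad A_v,\qquad v^{n_j}T_jA_v.$$
By Lemma~\ref{base} and (C1), no $T_j$ commutes with $v$. So the projections of the lines $T_j^{\pm1}A_v$ to $A_v$ have length at most $20\ell$, and they lie within $O(\ell)$ of the point given by that lemma. By Lemma~\ref{chain}, $W$ is hyperbolic, and its axis $\Lambda$ satisfies
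\begin{equation}\label{runs}
|S_j|=n_j\ell+O(\ell),\qquad|C_j|=O(\ell),\qquad|\Lambda\cap\Lambda_j|=n_j\ell+O(\ell).
\end{equation}
Use primes for the objects attached to $\theta'$, and assume $\Lambda'=\Lambda$.

We first show that the sets of lines $\{\Lambda_j\}$ and $\{\Lambda_j'\}$ coincide. For this we may assume $\ell'\le\ell$. The lines $\Lambda_1$ and $\Lambda_2$ are the axes of two non-commuting conjugates of $v$, and $W'$ fails to commute with at least one of them. By \eqref{overlap} and \eqref{runs},
$$M\ell/40\le\|W'\|\le67M\ell'.$$
So $\ell'\ge\ell/3000$. All the segments $S_j$ and $S_i'$ therefore have length at least $M\ell/6000$, while the gaps in each of the two sequences are $O(\ell)$. For large $M$, each $S_j$ shares more than $20\ell$ with some $S_i'$, and conversely. By \eqref{overlap} the corresponding lines are equal.

By \eqref{runs}, the lengths $|\Lambda\cap\Lambda_j|$ increase ten times in succession and then decrease once. The same holds for $\theta'$. This pattern determines the orientation of $\Lambda$ and the index modulo $11$. After conjugating $\theta'$ by a power of $W$, we may assume that $\Lambda_j'=\Lambda_j$ for all $j$.

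Now $v'$ and all the elements $g_j=w_j^{-1}w_j'$ lie in the abelian centralizer $C$ of $v$. With $e=v'v^{-1}$ we have $g_0=1$ and
\begin{equation}\label{double}
T_j'=(e^{n_j}g_{j-1})^{-1}\,T_j\,g_j.
\end{equation}
By (C1) and (C2), an element of $CT_jC$ has only one expression $\alpha T_j\beta$ with $\alpha,\beta\in C$. Comparing \eqref{double} for $j=1,2,3$ we get
$$g_1=g_2=g_3,\qquad e^Mg_0=e^{2M}g_1=e^{3M}g_2.$$
As $\Gamma$ is torsion-free, $e=1$ and $g_1=g_2=g_3=1$. Comparing $j=4,5$ and then $j=6,7$ gives $g_4=\dots=g_7=1$. Thus $\tau'=\tau$. Then $T_{10}'=T_{10}$ and $T_{12}'=T_{12}$, so $g_{10}=g_{11}=1$. Hence $\gamma^{s'}=\gamma^s$ and $s'=s$.
\end{proof}

We fix $M$, and pass to a proper geodesic $\delta$-hyperbolic space. Here an \emph{axis} of a loxodromic isometry is any geodesic line joining its fixed points at infinity. The following standard facts hold with a constant $c=c(\delta)\ge1$ (see \cite{CDP} and \cite[Section 2]{Coulon}).
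\begin{enumerate}
\item[(H1)] If $g$ moves both ends of a geodesic segment by at most $t$, then it moves all its points by at most $t+c$. Outside the $(2t+c)$-neighbourhoods of the ends, $g$ is $c$-close to a translation along the segment by a distance at most $t$.
\item[(H2)] A finite group of isometries moves some point by at most $c$. An isometry $h$ commuting with a loxodromic isometry $g$ moves each point of an axis of $g$ by at most $\|h\|+c$.
\item[(H3)] For every point $o$ we have $\|g\|\ge d(o,g^2o)-d(o,go)-c$. If $\|g\|\ge c$, then $o$ lies within $d(o,go)+c$ of any axis of $g$.
\end{enumerate}
The counterpart of \eqref{tight}, with a constant $D\ge0$, is:
\begin{equation}\label{acyl}
\begin{gathered}
\text{if $[g,h]\neq1$ and $(g,h)$ moves both $o$ and $o'$ by at most $t$,}\\
\text{then $d(o,o')\le20t+D$.}
\end{gathered}
\end{equation}

\begin{lem}\label{large}
Given $\delta$ and $D$, there is $L\ge10c$ with the following property. Let a CSA group with no non-trivial elements of order at most $L$ act on a proper geodesic $\delta$-hyperbolic space so that \eqref{acyl} holds.
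\begin{enumerate}
\item[a)] If $[x,y]\ne1$ and $E(x,y)\ge L$, then $[x,u(x,y)]\ne1$ and $\|u(x,y)\|\ge2E(x,y)$.
\item[b)] If $\theta$ is good and $E(\tau)\ge L$, then $W=W_s(\theta)$ satisfies $\|W\|>1$, and its centralizer is $\langle W\rangle$.
\item[c)] If in addition $\theta'$ is good, $E(\tau')\le E(\tau)$ and $1\ne W_{s'}(\theta')\in\langle W\rangle$, then $s=s'$ and $\tau'$ is conjugate to $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose one of the assertions fails for a sequence $L_n\to\infty$. Let $E_n\ge L_n$ be the energy of the pair or of the triple $\tau_n$ in the $n$-th counterexample, and let $o_n$ be a point moved by it by at most $E_n+1$. Divide the $n$-th metric by $E_n$, and take the limit along a non-principal ultrafilter, with base points $o_n$. This is a real tree.

Let $\Gamma$ be the subgroup of the ultraproduct formed by the sequences with $d(o_n,g_no_n)=O(E_n)$. It is a torsion-free CSA group, and its action on the tree satisfies \eqref{tight}. The limit pair or triple has energy $1$. Equations and inequations hold in $\Gamma$ exactly when they hold for almost all $n$. Lemmas \ref{univ} and \ref{treerigid}, together with the first part of (H3), give (a) for almost all $n$, and show that $\|W_n\|\to\infty$ in cases (b) and (c).

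By (H2) and (H3), any point moved by $O(E_n)$ by a non-trivial power of $W_n$ lies within $O(E_n)$ of the orbit $\langle W_n\rangle o_n$.

Suppose $g_n\notin\langle W_n\rangle$ commutes with $W_n$. The last observation applies to $g_no_n$. So, after multiplication by powers of $W_n$, the $g_n$ define an element $g\in\Gamma$. We have $W_s(\theta^g)=W$, so $\tau^g=\tau^{W^k}$ for some $k$ by Lemma~\ref{treerigid}. Then $gW^{-k}$ commutes with $x$ and $y$, and is trivial by (C1). This contradiction proves (b).

In (c), apply the observation to a point moved by $\tau_n'$ by at most $E_n+1$. After conjugation by powers of $W_n$, the frames $\theta_n'$ define a good frame $\theta'$ in $\Gamma$. Its value $W'$ is a non-zero power of $W$: the exponents are bounded, because $\|W_n\|/E_n$ has a positive limit. In particular $E(\tau')>0$. Lemma~\ref{treerigid} gives the conclusion of (c) for almost all $n$, a contradiction.
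\end{proof}

\section{A tower of hyperbolic groups}\label{tower}

Here we construct groups of exponent $pq$ as limits of hyperbolic groups. The choice between $p$ and $q$ is left free for each relator.

The \emph{cylinder} $Y_r$ of a loxodromic isometry $r$ of a $\delta'$-hyperbolic space $X$ is the $10\delta'$-neighbourhood of the union of its axes. The \emph{cone-off} $\dot X$ of radius $\rho$ over a family of cylinders is a length space obtained by attaching a hyperbolic cone of radius $\rho$ along each of them \cite[Section 5]{Coulon}. The complement of $X$ in $\dot X$ is the disjoint union of the open cones. On $X$ the new metric $\dot d$ satisfies
\begin{equation}\label{cone}
\dot d\le d,\qquad\text{and}\qquad d\le\pi\sinh(\dot d/2)\ \text{ whenever }\ \dot d<2\rho.
\end{equation}
We use the following case of the small cancellation theorem. See \cite[Theorem 6.11 and the rest of Section 6]{Coulon}, and also \cite[Theorem A.3]{CSe}.

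\begin{thm}\label{sc}
There are positive constants $\delta_0,\delta,\Delta_0,\rho_0$ with the following property. Let $G$ act properly and cocompactly on a proper geodesic $\delta'$-hyperbolic space $X$, where $\delta'\le\delta_0$, and let $\rho\ge\rho_0$. Let $\cF$ be a union of finitely many conjugacy classes of maximal elementary subgroups, each of them an infinite cyclic group $\langle r\rangle$. Let a positive integer $n(r)$ be assigned to each class. Assume that $n(r)\|r\|\ge100\pi\sinh\rho$, and that the $5\delta'$-neighbourhoods of the cylinders of distinct members of $\cF$ intersect in sets of diameter at most $\Delta_0$. Let $K$ be the subgroup generated by all the $r^{n(r)}$, and let $\dot X$ be the cone-off of radius $\rho$ over these cylinders. Then:
\begin{enumerate}
\item[i)] $\bar X=\dot X/K$ is proper, geodesic and $\delta$-hyperbolic, and $\bar G=G/K$ acts on it properly and cocompactly;
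\item[ii)] the image of $r$ in $\bar G$ has order $n(r)$;
\item[iii)] $\dot d(o,go)\ge\rho/20$ for all $o\in X$ and $1\ne g\in K$.
\end{enumerate}
\end{thm}

We now fix all the constants, in order. Take $\delta$ from Theorem~\ref{sc} and $c=c(\delta)$. Enlarge $c$ so that a loxodromic isometry $r$ moves the points of the $5\delta$-neighbourhood of $Y_r$ by at most $\|r\|+c$. Put
$$f(t)=\pi\sinh(3t/2),\qquad D=20f(10c)+22c+1.$$
Denoting by $|u|$ the length of the word $u$, choose $\eta>0$ with
$$\eta\delta\le\delta_0,\qquad\eta D\le1,\qquad\eta|u|\le1,\qquad\eta\,(20(1+c)+D)\le\Delta_0,$$
and put $\varepsilon=\eta/(\eta+f(10c))$. Take $L$ from Lemma~\ref{large}, put $L^+=f(L)/\eta$, and choose an integer $B\ge1$ with $2^BL>L^+$. Let $H\ge4|u|$ bound the lengths of $W_1,\dots,W_5,[x,a],[x,b],[a,b]$ as words in $x,y,z$.

Let $X_0$ be the quaternionic hyperbolic plane, scaled to be $\delta$-hyperbolic. A torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$ is residually finite and has property (T) \cite{BHV}. Passing to a subgroup of finite index, we get such a lattice $G_0$ in which every non-trivial element moves every point of $X_0$ by at least $L$. Choose $R>H^{B+2}L^+$ so large that some non-trivial commutator of $G_0$ moves a point by less than $R$. Finally, put $\rho=\max(\rho_0,1000R)$ and choose
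$$n_0>\max\bigl(L,\ 100\pi\sinh\rho/(\eta\varepsilon)\bigr).$$

Fix distinct primes $p,q\ge n_0$. Call an action of $G$ on $X$ \emph{standard} if:
\begin{enumerate}
\item[(S1)] $X$ is proper, geodesic and $\delta$-hyperbolic, and the action is proper and cocompact;
\item[(S2)] every non-trivial finite subgroup has order $p$ or $q$, and no element of infinite order commutes with a non-trivial element of finite order;
\item[(S3)] condition \eqref{acyl} holds;
\item[(S4)] $\|g\|\ge\varepsilon$ for every $g$ of infinite order.
\end{enumerate}

Conditions (S1) and (S2) imply that $G$ is a CSA group. Indeed, $G$ is hyperbolic. The maximal elementary subgroup containing an element of infinite order has no involutions and no non-trivial finite normal subgroups. So it is cyclic, and it is its own normalizer. The centralizer of a non-trivial element $g$ of finite order is a torsion subgroup, hence finite. So the normalizer of $\langle g\rangle$ is finite, and equals $\langle g\rangle$. These facts give (C1) and (C2). Thus Lemma~\ref{large} applies to standard actions.

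We also record a consequence of (H1):
\begin{equation}\label{middle}
\begin{gathered}
\text{if $(g,h)$ moves the ends of a segment $I$ by at most $t$, and $|I|>10t+2c$,}\\
\text{then $[g,h]$ and $[g,h]^g$ move by at most $6c$ the ends}\\
\text{of a subsegment of length $|I|-10t-2c$.}
\end{gathered}
\end{equation}
For, these words have length at most $6$ and zero exponent sums, and the intermediate translations are by at most $3t$. Since $L\ge10c$, it follows from \eqref{middle} and (H2) that the action of $G_0$ on $X_0$ is standard.

\vskip2mm
Given a standard action, let $\cF$ consist of all the infinite maximal elementary subgroups $\langle r\rangle$ with $\|r\|\le1$. They form finitely many conjugacy classes. Assign $n(r)\in\{p,q\}$ to these classes \emph{arbitrarily}. By (S3), (S4) and the choice of the constants, Theorem~\ref{sc} applies to the rescaled space $\eta X$. Let $\dot X$, $K$, $\bar G$, $\bar X$ be the resulting objects. By (iii),
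\begin{equation}\label{free}
\text{$\dot d(o,go)>10R$ whenever $1\ne g\in K$ and $\dot d(o,X)\le2R$.}
\end{equation}
By the definition of the quotient metric, if $\bar g$ moves $\bar o$ by less than $t$ and $o$ is a preimage of $\bar o$, then some preimage of $\bar g$ moves $o$ by less than $t$. Call a tuple in $G$ \emph{regular} if it is not contained in a member of $\cF$.

\begin{lem}\label{lift}
Let $S$ be a regular finite tuple which moves some point of $\dot X$ by less than $R$, and let $0<t\le R$.
\begin{enumerate}
\item[a)] If $S$ moves $o\in\dot X$ by less than $t$, then there is $o'\in X$ with $\dot d(o,o')<t$, and $S$ moves $o'$ by at most $f(t)$ in the metric of $\eta X$.
\item[b)] If $\bar S$ moves $\bar o$ by less than $t$, then $S$ moves some preimage $o$ of $\bar o$ by less than $t$. If moreover $g\in S$ and $(\bar g,\dots,\bar g^k)$ moves $\bar o$ by less than $t$, then $(g,\dots,g^k)$ moves $o$ by less than $t$.
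\item[c)] Any tuple with the same image as $S$ which moves some point of $\dot X$ by less than $R$ is conjugate to $S$ by an element of $K$.
\item[d)] If $S$ is a single element $g$, then $\bar g$ has the same order as $g$, and the centralizer of $g$ maps onto that of $\bar g$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\dot d(o,X)\ge t$, then $S$ keeps $o$ in its open cone. So $S$ lies in the stabilizer of that cone, which is a member of $\cF$. Hence $o'$ exists. It is moved by less than $3t$ in $\dot X$, and \eqref{cone} applies.

(b) Let $S$ move $o_0$ by less than $R$. By (H1), $\bar S$ moves the points of a geodesic from $\bar o_0$ to $\bar o$ by less than $R+c$. Subdivide it into steps of length at most $1$, and choose preimages $o_0,o_1,\dots,o_n=o$ of the division points with $\dot d(o_i,o_{i+1})<2$.

Suppose $S$ moves $o_i$ by less than $R+c$. As in (a), $o_i$ is within $R+c$ of $X$, so $o_{i+1}$ is within $2R$ of $X$. An entry $g$ of $S$ moves $o_{i+1}$ by less than $R+c+4$. Some preimage of $\bar g$ moves $o_{i+1}$ by less than $R+c$, and by less than $t$ if $i+1=n$. By \eqref{free} this preimage is $g$. The first assertion follows by induction.

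If $g^j$ moves $o$ by less than $t$ and $j<k$, then $g^{j+1}$ moves it by less than $2t$. By (a) and \eqref{free}, $g^{j+1}$ is the preimage of $\bar g^{j+1}$ moving $o$ by less than $t$. This gives the second assertion.

(c) Let the other tuple move $o$ by less than $R$. By (b), so does a $K$-conjugate of $S$. By (a) and \eqref{free}, the two tuples are equal.

(d) If $\bar g$ has finite order $k$, then $\langle\bar g\rangle$ moves some point by at most $c$. By (a), (b) and \eqref{free}, $g^k=1$. If $\bar h$ commutes with $\bar g$, then $g^h=g^e$ for some $e\in K$ by (c), and $he^{-1}$ commutes with $g$.
\end{proof}

\begin{lem}\label{step}
The action of $\bar G$ on $\bar X$ is standard.
\end{lem}

\begin{proof}
Condition (S1) is Theorem~\ref{sc}(i).

(S2) Let $\bar F$ be a finite subgroup. By (H2) its elements have preimages moving a common point $o$ by less than $10c$. If these lie in a member of $\cF$, then $|\bar F|\in\{1,p,q\}$ by Theorem~\ref{sc}(ii). Otherwise $o$ is within $10c$ of $X$. Then by \eqref{free} the preimages form a subgroup isomorphic to $\bar F$, with the same conclusion.

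Suppose $\bar g$ has infinite order and commutes with $\bar h\ne1$ of finite order. An axis of $\bar g$ is connected and unbounded, so it meets the image of $X$. By (H2), $\langle\bar h\rangle$ moves a point of this intersection by at most $c$. As before, the preimages moving the corresponding point of $X$ by less than $10c$ form a finite subgroup. Its element $h$ above $\bar h$ is regular, because the members of $\cF$ are torsion-free. By Lemma~\ref{lift}(d), $h$ commutes with a preimage of $\bar g$. This contradicts (S2) for $G$. In particular, $\bar G$ is a CSA group.

(S3) Let a non-commuting pair $(\bar g,\bar h)$ move the ends of a segment $I$ by at most $t$. We may assume $|I|>10t+2c$. By (C3) the two commutators in \eqref{middle} do not commute. Choose preimages of them which move a preimage of one end of the subsegment by less than $10c$. They do not commute, so they form a regular pair. By Lemma~\ref{lift}(b), the same pair moves a preimage of the other end by less than $10c$. Lemma~\ref{lift}(a) and (S3) for $G$ now give
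$$|I|-10t-2c\le20c+20f(10c)+\eta D.$$
Hence $|I|\le10t+D$.

(S4) Let $\bar g$ have infinite order, with $\|\bar g\|\le1$, and put $k=\lfloor1/\|\bar g\|\rfloor$. By (H2), $(\bar g,\dots,\bar g^k)$ moves some point by less than $10c$. Choose a preimage $g$ moving a point by less than $10c$. It has infinite order and is regular, so $\|g\|>1$ in $X$. By Lemma~\ref{lift}(a),(b), $g^k$ moves a point of $\eta X$ by at most $f(10c)$. Thus $k\eta\le f(10c)$, and $\|\bar g\|\ge1/(k+1)\ge\varepsilon$.
\end{proof}

Iterating, we get epimorphisms $G_0\to G_1\to\cdots$ and standard actions of $G_k$ on $X_k$. Denote by $\cF_k$ the family used at the $k$-th step, and by $G_\infty$ the direct limit. Call a tuple or an element of $G_k$ \emph{short} if its energy in $X_k$ is less than $R$. Call a tuple \emph{non-abelian} if two of its entries do not commute. Whatever the choices of the numbers $n(r)$, we have:
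\begin{enumerate}
\item[(T1)] Passing from $G_k$ to $G_{k+1}$ multiplies energies by at most $\eta$.
\item[(T2)] A short non-trivial element has a non-trivial image in $G_\infty$.
\item[(T3)] Two short tuples in $G_k$ with the same non-abelian image in $G_\infty$ are conjugate.
\item[(T4)] A non-abelian tuple in $G_{k+1}$ of energy less than $L$ has a preimage in $G_k$ of energy at most $L^+$.
\end{enumerate}
Indeed, the equivariant map $X_k\to X_{k+1}$ is $\eta$-Lipschitz, which gives (T1). Then (T2) follows from \eqref{free}. The tuples in (T3) become equal at some stage, and we descend by Lemma~\ref{lift}(c). Finally, (T4) follows from Lemma~\ref{lift}(a).

By (T1), (S4) and (S2), every non-trivial element of $G_\infty$ has order $p$ or $q$. The group $G_\infty$ is a CSA group, and it is non-abelian by (T2) and the choice of $R$.

\section{Ranks of pairs and the orders of word values}\label{ranks}

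The \emph{rank} $\rk(x,y)$ of a non-commuting pair in $G_\infty$ is the least $k$ such that the pair has a preimage in $G_k$ of energy less than $L$. It exists by (T1), and it is positive by the choice of $G_0$.

The rank can be read at a finite stage. Suppose the pair has a preimage $S$ in $G_k$ with $E(S)<L$. By (T1) and (T3),
\begin{equation}\label{local}
\rk(x,y)=\min\{j\le k\mid\text{$S$ has a preimage in $G_j$ of energy less than $L$}\}.
\end{equation}
The right-hand side does not depend on the later choices in the tower.

Denote by $\sigma$ the substitution $(x,y)\mapsto(x,u(x,y))$.

\begin{lem}\label{successor}
If $S$ is a non-commuting pair in $G_\infty$, then so is $\sigma S$, and
$$\rk S\le\rk\sigma S\le\rk S+1,\qquad\rk\sigma^BS>\rk S.$$
In particular, $G_\infty$ is infinite.
\end{lem}

\begin{proof}
Let $k=\rk S$. By (T4) and the minimality of $k$, there is a preimage $\tilde S$ in $G_{k-1}$ with $L\le E(\tilde S)\le L^+$. By Lemma~\ref{large}(a), the pairs $\sigma^j\tilde S$ do not commute, and
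$$2^jL\le E(\sigma^j\tilde S)\le H^jL^+.$$
For $j\le B$ these pairs and their commutators are short. So $\sigma^jS$ does not commute, by (T2). By (T3), every preimage of $\sigma^jS$ in $G_{k-1}$ has energy at least $2^jL$. Hence $\rk\sigma S\ge k$ by (T1). Since $2^BL>L^+$, (T1) and (T4) give $\rk\sigma^BS>k$.

On the other hand, $\sigma S$ has a preimage in $G_k$ of energy less than $|u|L$. Its image in $G_{k+1}$ has energy less than $L$.
\end{proof}

Call a triple $(x,y,z)$ in any group \emph{admissible} if $x$ commutes with neither $y$ nor $z$. If a frame has $[a,b]\ne1$, then its triple is admissible. For an admissible triple in $G_\infty$, Lemma~\ref{successor} shows that $x$ commutes with neither $a$ nor $b$. Therefore:
\begin{equation}\label{good}
\begin{gathered}
\text{a frame in $G_\infty$ is good if and only if $[a,b]\ne1$,}\\
\text{and each admissible triple in $G_\infty$ belongs to a good frame.}
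\end{gathered}
\end{equation}
For the second statement, notice that the two values of $b$ are conjugate by $x$. By (C2) they do not commute, so by (C1) $a$ cannot commute with both.

\begin{lem}\label{rigid}
Let $\theta,\theta'$ be good frames in $G_k$ whose triples have energy at most $L^+$. If $W=W_s(\theta)$ and $W'=W_{s'}(\theta')$ have infinite order and commute, then $s=s'$ and the triples are conjugate.
\end{lem}

\begin{proof}
We use induction on $k$. If the larger of the two energies is at least $L$, apply Lemma~\ref{large}(b),(c). This covers the case $k=0$.

Otherwise lift both triples to $G_{k-1}$ by (T4). The lifted frames are good. Their values $\tilde W,\tilde W'$ are short. They are regular and of infinite order, because their images have infinite order. By (H2), the pair $(W,W')$ moves a point of an axis of $W$ by at most $HL+c<R$. By Lemma~\ref{lift}(b), after conjugating the second lifted frame by an element of $K$, the pair $(\tilde W,\tilde W')$ moves a point of the cone-off by less than $R$. The commutator of this pair lies in $K$, so it is trivial by Lemma~\ref{lift}(a) and \eqref{free}. The induction hypothesis applies.
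\end{proof}

Let $\xi\colon\N^2\to\{0,1\}$ be any function. Define the \emph{label} of an admissible triple $\tau$ in $G_\infty$ as
$$\lambda(\tau)=\bigl(\rk(x,y)\bmod2,\ \ \rk(x,z)\bmod2,\ \ \xi(\rk(x,y),\rk(x,z))\bigr)\in\{0,1\}^3.$$
Put $\nu_1(\tau)=p$ and $\nu_2(\tau)=q$. For $i=1,2,3$ put $\nu_{2+i}(\tau)=p$ if the $i$-th bit of $\lambda(\tau)$ is $0$, and $\nu_{2+i}(\tau)=q$ if it is $1$. These numbers are invariant under conjugation of $\tau$.

\begin{lem}\label{orders}
The tower can be chosen so that $W_s(\theta)$ has order $\nu_s(\tau)$ for every good frame $\theta=(\tau,\kappa)$ in $G_\infty$ and every $s=1,\dots,5$.
\end{lem}

\begin{proof}
Assume that $G_0,\dots,G_k$ have been built. Consider a good frame $\theta'$ in $G_k$ with $E(\tau')<L$. Its image in $G_\infty$ will be good by (T2). By \eqref{local}, the numbers $\nu_{s'}$ of this image are already determined; denote them by $\nu_{s'}(\tau')$.

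Take a representative $\langle r\rangle$ of each conjugacy class in $\cF_k$. If it contains a non-trivial element $W_{s'}(\theta')$ for such a frame, choose one such $\theta'$ and $s'$, and put $n(r)=\nu_{s'}(\tau')$. Otherwise put $n(r)=p$. This defines the tower.

Now let $\theta$ be a good frame in $G_\infty$. Consider the first stage at which $\tau$ has a preimage of energy less than $L$, and apply (T4). We get a preimage $\theta_j$ in some $G_j$ with $L\le E(\tau_j)\le L^+$. Denote its images in the later groups $G_k$ by $\theta_k$. All these frames are good, and all the elements $W_s(\theta_k)$ are short.

By Lemma~\ref{large}(b), $W_s(\theta_j)$ has infinite order. By Lemma~\ref{lift}(d), the order stays infinite as long as the element is regular. By (T1) and (S4) it does not stay infinite forever. So for some $k\ge j$ the element $W_s(\theta_k)$ has infinite order and lies in a member $\langle r\rangle$ of $\cF_k$. Since $\|r\|\le1$, Lemma~\ref{large}(b) forces $E(\tau_k)<L$.

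Hence the first case of our rule was used for this class. That is, $n(r)=\nu_{s'}(\tau')$ for a good frame $\theta'$ with $E(\tau')<L$ and $1\ne W_{s'}(\theta')\in\langle r\rangle$. By Lemma~\ref{rigid}, $s'=s$ and $\tau'$ is conjugate to $\tau_k$. So $n(r)=\nu_s(\tau)$. The order of $W_s(\theta)$ divides this prime, and $W_s(\theta)\ne1$ by (T2).
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{proof}

A \emph{clause} is a universally quantified disjunction of group equations $e_1=1\vee\dots\vee e_k=1$. By a classical device, we associate with it the law
\begin{equation}\label{law}
[\dots[[e_1,e_2^{t_2}],e_3^{t_3}],\dots,e_k^{t_k}]=1,
\end{equation}
where $t_2,\dots,t_k$ are new variables. Any group satisfying the clause satisfies the law. The converse holds in a non-abelian simple group, because there no non-trivial element centralizes a non-trivial conjugacy class.

\begin{proof}[Proof of Theorem~\ref{main}]
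Let $\cP$ be a set of $m\times m$ arrays, and put $Q=\{0,1,\dots,Bm\}$. Call an array $\lambda\colon Q^2\to\{0,1\}^3$ \emph{legal} if it has the form
$$\lambda(i,j)=\bigl(\alpha(i)\bmod2,\ \ \beta(j)\bmod2,\ \ \zeta(\alpha(i),\beta(j))\bigr),$$
where:
\begin{enumerate}
\item[i)] the functions $\alpha,\beta\colon Q\to\Z$ have increments $0$ or $1$, and $\alpha(i+B)>\alpha(i)$ and $\beta(i+B)>\beta(i)$ whenever $i,i+B\in Q$;
\item[ii)] $\zeta$ is a binary function on the rectangle $\alpha(Q)\times\beta(Q)$, all of whose $m\times m$ blocks belong to $\cP$.
\end{enumerate}
We may take $\alpha(0),\beta(0)\in\{0,1\}$, so the legal arrays can be listed effectively.

Say that a frame $\theta$ in any group \emph{displays} $(\lambda_1,\lambda_2,\lambda_3)\in\{0,1\}^3$ if $[a,b]\ne1$ and, for $i=1,2,3$,
$$W_{2+i}(\theta)^q\ne1\ \text{ when }\lambda_i=0,\qquad W_{2+i}(\theta)^p\ne1\ \text{ when }\lambda_i=1.$$
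This is a conjunction of inequations. For a triple $\tau=(x,y,z)$ put
$$y_0=y,\quad z_0=z,\quad y_{i+1}=u(x,y_i),\quad z_{j+1}=u(x,z_j),\quad\tau_{ij}=(x,y_i,z_j).$$
Consider the following conditions on a group, imposed for all $x,y,z$:
\begin{enumerate}
\item[(L1)] $x^{pq}=1$.
\item[(L2)] Either $[x,y]=1$, or $[x,z]=1$, or $W_1(\tau,\kappa)^p=W_2(\tau,\kappa)^q=1$ for some $\kappa\in\{0,1\}$.
\item[(L3)] For every illegal array $\lambda$ and every function $\kappa\colon Q^2\to\{0,1\}$, there is $(i,j)\in Q^2$ such that the frame $(\tau_{ij},\kappa(i,j))$ does not display $\lambda(i,j)$.
\end{enumerate}
Condition (L2) is a conjunction of four clauses. Condition (L3) has one clause for each $\lambda$ and $\kappa$. Let $\V_\cP$ be defined by (L1) and the laws \eqref{law} of all these clauses. This finite set of laws is computable from $\cP$.

\vskip2mm
We start with statement (b). Let $\xi$ be a solution of $\cP$, and let $G_\infty$ be the group given by Lemma~\ref{orders}. It satisfies (L1). It satisfies (L2) by \eqref{good} and Lemma~\ref{orders}.

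By the same two facts, a frame in $G_\infty$ can display only the label of its triple, and only if it is good. So if the frames $(\tau_{ij},\kappa(i,j))$ display an array $\lambda$, then $\lambda(i,j)=\lambda(\tau_{ij})$. By Lemma~\ref{successor} this array is legal, with
$$\alpha(i)=\rk(x,y_i),\qquad\beta(j)=\rk(x,z_j),\qquad\zeta=\xi.$$
Thus (L3) holds, and $G_\infty\in\V_\cP$. This group is infinite by Lemma~\ref{successor}. As a quotient of $G_0$, it is finitely generated and has property (T).

\vskip2mm
For statement (a), suppose $\V_\cP$ contains an infinite finitely generated group. The restricted Burnside problem for exponent $pq$ has a positive solution, by \cite{Kostrikin,HH} and Burnside's $p^aq^b$ theorem. So this group has a least subgroup of finite index. That subgroup is infinite and finitely generated, and has no non-trivial finite quotients. Hence it maps onto an infinite simple group $S\in\V_\cP$. Being non-abelian and simple, $S$ satisfies (L1)--(L3). We will read a solution of $\cP$ from $S$.

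Let $\tau$ be an admissible triple in $S$, and take $\kappa$ from (L2). We claim that $W_s(\tau,\kappa)\ne1$ for $s\in\{0,3,4,5\}$. Otherwise $W_1=\gamma^{1-s}$ and $W_2=\gamma^{2-s}$, so that
$$\gamma^{(1-s)p}=\gamma^{(2-s)q}=\gamma^{pq}=1.$$
Both $1-s$ and $2-s$ are coprime to $pq$. Hence $\gamma^p=\gamma^q=1$ and $\gamma=1$, contrary to admissibility.

From $W_0\ne1$ we get $[a,b]\ne1$. Each of the non-trivial elements $W_3,W_4,W_5$ has a non-trivial $p$-th or $q$-th power, so the frame displays some element of $\{0,1\}^3$. Also $a\ne1$ and $b\ne1$, so $x$ commutes with neither $y_1$ nor $z_1$.

Now take non-commuting $x,y\in S$ and put $\tau=(x,y,y)$. By induction, all the triples $\tau_{ij}$, $(i,j)\in\N^2$, are admissible. For each of them choose a frame and an element $\lambda(i,j)\in\{0,1\}^3$ displayed by it. Applying (L3) to $\tau_{ij}$, we see that the restriction of $\lambda$ to each window $(i,j)+Q^2$ is legal.

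Adjacent positions lie in a common window. So the first bit of $\lambda(i,j)$ depends only on $i$, and the second only on $j$. Let $\alpha(i)$ count the changes of the first bit between $0$ and $i$, and define $\beta(j)$ in the same way for the second bit. On each window these functions differ by constants from the functions witnessing its legality. Hence $\alpha$ and $\beta$ map $\N$ onto $\N$, and each grows by at least $m$ across a window.

The third bit does not change along a step which preserves $\alpha$ and $\beta$. So it equals $\xi(\alpha(i),\beta(j))$ for a well-defined function $\xi\colon\N^2\to\{0,1\}$. The $m\times m$ block of $\xi$ with corner $(\alpha(i),\beta(j))$ is covered by the window $(i,j)+Q^2$, so it belongs to $\cP$. Thus $\xi$ is a solution of $\cP$. This proves (a), and with it the theorem.
\end{proof}

\begin{rem}
The two primes are needed in order to express a negation. In $G_\infty$ a non-trivial element fails the equation $g^p=1$ exactly when it satisfies the equation $g^q=1$. For this reason our argument does not cover the subvarieties of $\B_p$ for a single prime $p$. Also, the number of variables in our laws grows with $\cP$.
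\end{rem}

\section{Comparison with earlier results}\label{comparison}

The Adian--Rabin theorem shows that finiteness of a finitely presented group is undecidable, and R.~Coulon and D.~Gruber \cite{CG} have an analogue of it for groups finitely presented within a Burnside variety. These results concern defining relations, each of which is imposed on one tuple of generators. A law is imposed on all tuples at once. This is why Lemmas \ref{successor} and \ref{orders} have to treat every non-commuting pair and every good frame.

The best known result in the positive direction is recent:

\begin{thm}[M.~Ren and M.~Yue {\cite[Theorem 1.4]{RY}}]\label{ry}
For every $n\ge1$ the locally finite groups of exponent dividing $n$ form a finitely based variety, and a finite basis of it can be computed from $n$.
\end{thm}

A finite set of laws defines a locally finite variety exactly when, for some $n$, it implies the basis of Theorem~\ref{ry}. So the finite sets of laws with this property are recursively enumerable. Berger's proof reduces the halting problem to the non-existence of a solution of a domino problem. Theorem~\ref{main} therefore determines the exact complexity:

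\begin{cor}
The set of finite systems of group laws which define locally finite varieties is $\Sigma^0_1$-complete. The same is true within $\B_{pq}$, for distinct primes $p,q\ge n_0$.
\end{cor}

\section{Applications of the theorem}

Finitely many group laws are equivalent to a single one, their product written in disjoint sets of variables. The two alternatives in Theorem~\ref{main} thus give:

\begin{cor}
For none of the following properties is there an algorithm deciding, from a group word $w$, whether the variety defined by the law $w=1$ has it:
\begin{enumerate}
\item[a)] the variety is locally finite;
\item[b)] all its groups are amenable;
\item[c)] all its finitely generated groups are residually finite;
\item[d)] all its finitely generated groups are soluble;
\item[e)] it is generated by its finite groups.
\end{enumerate}
\end{cor}

\begin{proof}
If $\cP$ has no solution, then $\V_\cP$ is locally finite and has all five properties. For (d) we use Burnside's $p^aq^b$ theorem.

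If $\cP$ has a solution, then $\V_\cP$ contains an infinite finitely generated group with property (T). Such a group is not amenable, hence not soluble. By the solution of the restricted Burnside problem it is not residually finite. For the same reason, a subvariety of $\B_{pq}$ generated by finite groups is locally finite. So all five properties fail.
\end{proof}

Finally, we return to semigroups. In contrast with Sapir's algorithms for nil-semigroups and for the restricted problem \cite{Sapir87,Sapir91}, we have:

\begin{cor}
No algorithm decides whether a finite set of semigroup identities defines a locally finite variety.
\end{cor}

\begin{proof}
Put $n=pq$. The identities $x^ny=y$ and $yx^n=y$ define the groups of exponent dividing $n$ among semigroups. In each law of $\V_\cP$ replace the inverse of a variable by its $(n-1)$-th power, and $1$ by $x^n$. Together these identities define $\V_\cP$ as a variety of semigroups. In a group of finite exponent every non-empty subsemigroup is a subgroup, so local finiteness means the same in both languages. Theorem~\ref{main} applies.
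\end{proof}

\end{document}
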